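# The Neumann and regularity problems for t-independent elliptic systems without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hofmann, Mitrea and Morris solved the boundary value problems for $-\operatorname{div}A(x)\nabla$ in $\mathbb R^{n+1}_+$ when $A$ is uniformly close to a real symmetric matrix. We go beyond this in two ways. First, it suffices that on each cube $A$ be close *in mean* to a solvable matrix, which may change from cube to cube. Second, we treat *every* bounded elliptic complex $t$-independent system. Variational solutions with $L^2$ Neumann or regularity data satisfy a weighted $L^2$ maximal estimate and an $L^\delta$ maximal estimate, and their gradients have boundary values almost everywhere. The exponent $\delta>0$ cannot be chosen independently of the ellipticity constant.

## 1. Introduction

Let $n\ge2$, $m\ge1$ and $V=\mathbb C^{mn}\times\mathbb C^m$, with elements $\xi=(\xi_\parallel,\xi_\perp)$. Let $\mathcal A(\Lambda)$ be the set of measurable $A:\mathbb R^n\to\mathcal L(V)$ with
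$$|A(x)|\le\Lambda,\qquad \operatorname{Re}A(x)\xi\cdot\bar\xi\ge\Lambda^{-1}|\xi|^2 .$$
We study $Lu=-\operatorname{div}A(x)\nabla u=0$ for $u=u(x,t)\in\mathbb C^m$, $t>0$.

Write $f_u$ for the trace of $u$, and $g_u$ for the weak boundary value of $(A\nabla u)_\perp$. The *datum* of $u$ is $h=g_u$ in the Neumann problem (N), and $h=\nabla_xf_u$ in the regularity problem (R). An *energy solution* is a solution with $\nabla u\in L^2(\mathbb R^{n+1}_+)$.

Let $\widetilde N$ be the nontangential maximal function of $L^2$ Whitney averages. We call (N) or (R) *$K$-solvable* for $A$ if $\|\widetilde N(\nabla u)\|_2\le K\|h\|_2$ for all energy solutions with datum $h\in L^2$.

We write $\langle F\rangle_E$ for the average of $F$ over $E$, and $\|F\|_{q,E}=\langle|F|^q\rangle_E^{1/q}$.

### Known results

Hofmann, Mitrea and Morris [HMM], building on [KP, AAAHK], considered $m=1$ and $\|A-A_0\|_\infty$ small, with $A_0$ real symmetric. For some $\epsilon'>0$ they proved well-posedness of
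$$\begin{gathered}(N)_p,\ (R)_p\quad(1-\epsilon'<p<2+\epsilon'),\qquad (D)_q\quad(2-\epsilon'<q<\infty),\\ (D)_{BMO},\qquad (D)_{\dot C^\alpha}\quad(0<\alpha<\epsilon').\end{gathered}\tag{1.1}$$
Here $(D)$ is the Dirichlet problem, and Hardy spaces are used when $p\le1$. The other relevant results are these.

* For systems, the $L^2$ problems are solvable for Hermitian, constant and block diagonal matrices, and for their small $L^\infty$ perturbations [AAM]. Block triangular matrices give one of (N) and (R) [AMM].
* Layer potential bounds near $p=2$ hold for all $A$ [R, AS]. Solvability at one exponent yields uniqueness, duality and extrapolation results [AM1, AM2, AE].
* For real non-symmetric equations, $(D)_q$ and $(R)_p$ are solvable for some exponents [HKMP1, HKMP2]. In the plane, so is $(N)_p$ [KR].
* For $n\ge2$, Mourgoglou [Mo] recently found a real $A$ for which $(N)_p$ fails for every $p\ge1$.

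To my knowledge, the available perturbation theorems within the $t$-independent class require smallness in $L^\infty$. For general $A$, I know of no maximal estimate for $\nabla u$ in terms of the datum, at any exponent, and of no theorem on almost everywhere convergence of $\nabla u$.

### New results

Let $B^+(x,r)$ be the upper half of the ball $B((x,0),r)$. For a cube $Q\subset\mathbb R^n$ put
$$\mathcal C_QF(x)=\sup_{0<r\le\ell(Q)}\|F\|_{2,B^+(x,r)}.$$
This controls $\widetilde NF$ truncated at height $\ell(Q)/2$.

**Theorem 1 (arbitrary coefficients).** There are $\delta\in(0,1)$ and $C$, depending only on $n,m,\Lambda$, with the following property. For every $A\in\mathcal A(\Lambda)$ and every cube $Q$ there is a weight $0<\omega\le1$ on $Q$, with $\langle\omega^{-\delta}\rangle_Q\le C$, such that
$$\big\langle\omega\,\mathcal C_Q(\nabla u)^2\big\rangle_Q^{1/2}+\|\mathcal C_Q(\nabla u)\|_{\delta,Q}\le C\big(\|h\|_{2,9Q}+\|\nabla u\|_{2,D}\big)\tag{1.2}$$
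for every solution $u\in W^{1,2}(D)$, $D=9Q\times(0,2\ell(Q))$, with Neumann or regularity datum $h\in L^2(9Q)$.

Moreover, for almost every $x\in Q$ there is a vector $\nabla u(x,0)\in V$ with
$$\lim_{r\to0}\|\nabla u-\nabla u(x,0)\|_{2,B^+(x,r)}=0.$$
It satisfies $(A(x)\nabla u(x,0))_\perp=h(x)$ in case (N), and $\nabla u(x,0)_\parallel=h(x)$ in case (R).

For energy solutions $\|\nabla u\|_2\lesssim\|h\|_{\dot H^{-1/2}}$, so the datum alone controls the right side of (1.2). Uniqueness holds in the energy class. We do not claim uniqueness under the $L^\delta$ bound alone.

**Theorem 2 (perturbation in mean).** Fix one of the problems (N), (R). For every $K$ there are $\varepsilon>0$ and $s_0>2$, depending only on $n,m,\Lambda,K$, with the following property. Let $A\in\mathcal A(\Lambda)$. Suppose that for every cube $Q$ there is $A_Q\in\mathcal A(\Lambda)$ for which the problem is $K$-solvable and
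$$\langle|A-A_Q|\rangle_Q\le\varepsilon.\tag{1.3}$$
Then energy solutions for $A$ satisfy $\|\widetilde N(\nabla u)\|_s\le C_s\|h\|_s$ for $2\le s\le s_0$.

**Corollary 3.** Let $A\in\mathcal A(\Lambda)$ satisfy (1.3) on every cube, with $A_Q\in\mathcal A(2\Lambda)$ and $\varepsilon=\varepsilon(n,m,\Lambda)$ small.

1. Suppose each $A_Q$ is Hermitian, constant or block diagonal, the type depending on $Q$. Then $(N)_2$, $(R)_2$ and $(D)_2$ are well-posed for $L$ and $L^*$.
2. Suppose $m=1$ and each $A_Q$ is either real symmetric or complex constant. Then all the problems (1.1) are well-posed for $L$ and $L^*$.
3. Suppose $m=1$ and each $A_Q$ is a real symmetric matrix plus a constant real antisymmetric matrix. Then the regularity and Dirichlet problems in (1.1) are well-posed for $L$ and $L^*$.

Well-posedness here is the compatible well-posedness of [AM2]. For $(D)_q$, uniqueness also holds in the nontangential class [AE].

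The hypothesis of [HMM] is the case $A_Q=A_0$ of part 2. Parts 1 and 2 also cover all complex matrices of small BMO norm. Part 3 applies whenever
$$\|\operatorname{Im}A\|_\infty+\|\operatorname{Re}(A-A^T)\|_{BMO}\quad\text{is small.}$$
For a mixed example, let $A_0(x)$ be any real symmetric elliptic matrix and $A_1$ any constant complex elliptic matrix. Let $0\le\theta\le1$ have small BMO norm and take the values $0$ and $1$ on open sets. Then
$$A=I+(1-2\theta)_+(A_0-I)+(2\theta-1)_+(A_1-I)$$
satisfies part 2, as one sees by replacing $\theta$ with $\langle\theta\rangle_Q$.

**Theorem 4 (sharpness).** For every $n\ge2$ and $p>0$ there are a real elliptic $t$-independent $A$, with $m=1$, and an energy solution $u$ such that $g_u\in L^2\cap L^\infty$ and $\widetilde N(\nabla u)\notin L^p_{\rm loc}$.

So no fixed $\delta>0$ works in Theorem 1 for all $\Lambda$. The proof of Theorem 4 is a variant of the construction in [Mo].

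### Method

We replace the Rellich identity by a martingale inequality. At most scales, $A$ is close to a constant matrix in the sense of homogenization, with errors satisfying a Carleson condition. At those scales the excess of a solution decays. The decay pays for the variance of the martingale of boundary averages.

The test functions are in the spirit of the solution of the Kato problem [AHLMT]. We also adapt the energy increment idea of Armstrong–Smart [ArS], the compactness method of Avellaneda–Lin [AL], the almost supermartingales of Robbins–Siegmund [RS], and the comparison method of Caffarelli–Peral [CP].

## 2. Preliminaries

We treat both problems together. Put $\pi\xi=\xi_\perp$ in case (N) and $\pi\xi=\xi_\parallel$ in case (R).

A function $w\in W^{1,2}(P\times(0,r))$ is a *solution with source $H$ and datum $h$* if its flux $J=A\nabla w+H$ is divergence free and $h$ is the boundary value of $\pi(\nabla_xw,J_\perp)$. A *null solution* has $H=0$ and $h=0$.

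### Standard estimates

Fix an even $\varphi\in C_c^\infty(B(0,1))$ with integral one. Acting componentwise, put
$$\mathcal Ph(x,t)=\big((y\varphi)_t*h,\ \varphi_t*h\big)(x),\qquad \varphi_t=t^{-n}\varphi(\cdot/t).$$
Since $\partial_t\varphi_t=-\operatorname{div}_x(y\varphi)_t$, the field $\mathcal Ph$ is divergence free with normal trace $h$. Also $|\nabla(\varphi_t*f)|\lesssim|\mathcal P\nabla_xf|$.

Choose $2<q_0<q_1<2(n+1)/n$ so that Meyers' estimates [Me, Gi] hold for exponents in $[2,q_1]$. We use them in the interior, at a flat boundary with zero trace or zero conormal derivative, and for the Dirichlet problem in a cube. Below, $q\in\{q_0,q_1\}$.

Let $D\subset D'$ be boxes of size comparable to $\ell$, resting on $\{t=0\}$, with $D$ at distance $\gtrsim\ell$ from the top and sides of $D'$. Then
$$\|\nabla w\|_{q,D}\lesssim\ell^{-1}\|w-W\|_{2,D'}+\|H\|_{q,D'}+\|\mathcal Ph\|_{q,D'}.\tag{2.1}$$
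Here $W$ is any constant in case (N), and $W=\varphi_t*f_w$ in case (R). To see this, subtract $\mathcal Ph$ from the flux in case (N), or $W$ from $w$ in case (R), and apply the Meyers and Caccioppoli inequalities. By Poincaré's inequality, the first term on the right may be replaced by $\|\nabla w\|_{2,D'}$.

We also use the compactness theorem of Murat and Tartar [MT], which holds for systems under our ellipticity condition. On a box $D$, any sequence $A_k\in\mathcal A(\Lambda)$ has a subsequence with an *H-limit* $\bar A(x,t)$. This limit satisfies $\operatorname{Re}\bar A\ge\Lambda^{-1}$ and $|\bar A|\le\Lambda^3$. If $z_k\rightharpoonup z$ in $W^{1,2}(D)$ and $\operatorname{div}A_k\nabla z_k$ converges strongly in $W^{-1,2}(D)$, then $A_k\nabla z_k\rightharpoonup\bar A\nabla z$ in $L^2(D)$.

### The grid

We use a $\kappa$-adic grid of cubes. The integer $\kappa=\kappa(n,m,\Lambda)\ge100$ is fixed in Lemma 3.2. Constants may depend on $\kappa$, except in (2.1) and Lemma 2.2. The symbol $R'$ always denotes a child of $R$, and $\hat R$ is its parent. Put
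$$T_R=3R\times(0,\ell(R)),\qquad [F]_{q,R}=\|F\|_{q,T_R},\qquad \alpha_h(R)=[\mathcal P(h-\langle h\rangle_R)]_{q_1,R}.$$
Functions of $x$ are regarded as independent of $t$. Note that $\alpha_h(R)$ depends only on $h|_{5R}$.

**Lemma 2.1.** $\sum_R\alpha_h(R)^2|R|\lesssim\|h\|_2^2$.

*Proof.* Decompose $h=\sum_sh_s$ into martingale differences. Here $h_s$ is constant on grid cubes of side $s$ and has mean zero on their parents. Let $a=(n+1)/q_1-n/2\in(0,1/2)$. We claim that
$$\sum_{\ell(R)=\ell}\alpha_{h_s}(R)^2|R|\lesssim\min(s/\ell,\ell/s)^{2a}\|h_s\|_2^2.$$

If $\ell\le s$, then $\alpha_{h_s}(R)\lesssim\sup_{5R}|h_s|$, and it vanishes unless $5R$ meets the boundary of a grid cube of side $s$. This gives the factor $\ell/s$.

If $\ell>s$, rescale so that $\ell=1$. Then $\langle h_s\rangle_R=0$, and cancellation gives
$$\|\mathcal Ph_s(\cdot,t)\|_{L^{q_1}(3R)}\lesssim\min(1,s/t)\|h_s\|_{L^{q_1}(5R)}\le\min(1,s/t)\,s^{n/q_1-n/2}\|h_s\|_{L^2(5R)}.$$
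Integrating in $t$ gives $\alpha_{h_s}(R)\lesssim s^a\|h_s\|_{L^2(5R)}$. This proves the claim.

The lemma follows from Minkowski's inequality, Young's inequality on $\mathbb Z$, and orthogonality of the $h_s$. ∎

**Lemma 2.2.** Suppose $\nabla w,J\in L^q(T_R)$ and $\operatorname{div}J=0$. Then
$$\mu_R=\lim_{\tau\to0}\langle(\nabla_xw,J_\perp)\rangle_{R\times(0,\tau)}$$
exists, and $|\mu_R|\lesssim[\nabla w]_{q,R}+[J]_{q,R}$. It is the average of the $\mu_{R'}$. If $\pi(\nabla_xw,J_\perp)$ has boundary value $h\in L^2(3R)$, then $\pi\mu_R=\langle h\rangle_R$.

*Proof.* Take $\ell(R)=1$. Put $F=(\nabla_xw,J_\perp)$ and $Z=|\nabla w|+|J|$. Let $\chi_\tau=\min(1,\operatorname{dist}(\cdot,R^c)/\tau)$ and $S_\tau=R\cap\{\chi_\tau<1\}$.

We have $\partial_tF=(\nabla_x\partial_tw,-\operatorname{div}_xJ_\parallel)$. So the oscillation of $I(t)=\int\chi_\tau F(x,t)\,dx$ on $(0,\tau)$ is at most
$$C\tau^{-1}\iint_{S_\tau\times(0,\tau)}Z\lesssim\tau^{1-2/q}[Z]_{q,R}.$$
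The same quantity bounds the error made by inserting $\chi_\tau$ in the average of $F$ over $R\times(0,\tau')$, for $\tau/2\le\tau'\le\tau$.

Since $q>2$, these errors are summable over dyadic $\tau$. This gives the limit and its bound. Additivity is clear. Finally, $\pi I(0)=\int\chi_\tau h\to\int_Rh$. ∎

Applying the lemma on $R'$ with $w=0$ and $J=\mathcal P(h-\langle h\rangle_R)$ gives
$$|\langle h\rangle_{R'}-\langle h\rangle_R|\lesssim\alpha_h(R).\tag{2.2}$$

## 3. Frames and excess decay

Put $\underline A\xi=(\xi_\parallel,(A\xi)_\perp)$. By ellipticity, $\underline A$ and $\underline A^{-1}$ are bounded.

A *stationary field* on a cube $S\subset\mathbb R^n$ is a field $G=(\nabla_x\phi,\tau)$ with $\phi\in W^{1,2}(S)$, $\tau\in\mathbb C^m$ and $\operatorname{div}_x(AG)_\parallel=0$. It is the gradient of the solution $\phi(x)+t\tau$, whose datum is $\pi\underline AG$.

A *frame* is an $\mathcal L(V)$-valued function $\Phi$ whose columns are stationary fields. We write $\Gamma=\underline A\Phi$. We shall use frames on $5R$ such that
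$$\|\Phi\|_{q_1,5R}\le K_0,\qquad|\langle\Gamma\rangle_R^{-1}|\le K_0,\qquad\alpha_\Phi(R)+\alpha_{A\Phi}(R)\le\varepsilon_0.\tag{3.1}$$

A family of grid cubes is *Carleson* if its members inside any grid cube $P$ have total measure at most $C|P|$.

**Lemma 3.1.** Given $\kappa$, there is $K_0$ with the following property. Let $0<\varepsilon_0<1$ and let $Q$ be a grid cube. The grid cubes $R\subset Q$ can be labelled good or bad so that:

(a) each good $R$ carries a frame $\Phi^R$ satisfying (3.1);

(b) $Q$ is bad, and a good child of a good cube inherits its frame by restriction;

(c) if $\gamma_R=\alpha_{\Phi^R}(R)+\alpha_{A\Phi^R}(R)$ when $R$ and all its children are good, and $\gamma_R=1$ otherwise, then
$$\sum_{R\subset P}\gamma_R^2|R|\le C(\varepsilon_0)|P|\quad\text{for all grid cubes }P\subset Q.$$

*Proof. Step 1: projections.* Let $\mathcal H(S)$ be the closed subspace of $L^2(S;V)$ consisting of the fields $\underline AG$ with $G$ stationary on $S$. Let $\Gamma_S\xi$ be the orthogonal projection of the constant $\xi$ onto $\mathcal H(S)$. Then $\langle\Gamma_S\rangle_S=\langle\Gamma_S^*\Gamma_S\rangle_S\le I$. We claim that
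$$\langle\Gamma_S\rangle_S\ge c_0I,\qquad c_0=c_0(n,m,\Lambda)>0.\tag{3.2}$$

For $\zeta\in V$, the Lax–Milgram lemma gives a stationary field $G=\zeta+(\nabla_x\phi,0)$ with $\phi\in W_0^{1,2}(S)$. It satisfies $\langle G\rangle_S=\zeta$, $\|G\|_{2,S}\lesssim|\zeta|$, and
$$\operatorname{Re}\langle AG\rangle_S\cdot\bar\zeta=\operatorname{Re}\langle AG\cdot\bar G\rangle_S\ge\Lambda^{-1}|\zeta|^2.$$
Thus $\zeta\mapsto\langle AG\rangle_S$ is a bounded elliptic matrix, and so $\zeta\mapsto\langle\underline AG\rangle_S$ has a bounded inverse.

Hence every $\xi$ is the mean of some $Z\in\mathcal H(S)$ with $\|Z\|_{2,S}\lesssim|\xi|$. Then
$$|\xi|^2=\langle Z\cdot\overline{\Gamma_S\xi}\rangle_S\lesssim|\xi|\,\|\Gamma_S\xi\|_{2,S},$$
which proves (3.2).

*Step 2: stopping.* Use the Hilbert–Schmidt norm and put $\theta(S)=\int_S|\Gamma_S|^2\le(\dim V)|S|$. If $\mathcal F$ is a finite partition of $S$ into cubes, then $\mathcal H(S)\subset\bigoplus_{R\in\mathcal F}\mathcal H(R)$. By Pythagoras' theorem,
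$$\sum_{R\in\mathcal F}\int_R|\Gamma_R-\Gamma_S|^2=\sum_{R\in\mathcal F}\theta(R)-\theta(S).\tag{3.3}$$
So $d(R)=\sum_{R'}\theta(R')-\theta(R)$ is nonnegative, and telescoping gives $\sum_{R\subset P}d(R)\le(\dim V)|P|$.

Define *starting cubes* recursively. The first is $Q$. The successors of a starting cube $S$ are the maximal $R\subset S$ with $\|\Gamma_R-\Gamma_S\|_{2,R}>c_0/2$, and these are again starting cubes. Let $\mathcal R(S)$ consist of the cubes for which $S$ is the smallest starting cube containing them.

Apply (3.3) to the partition obtained by stopping at the successors of $S$ or at generation $j$, and let $j\to\infty$. This gives
$$\frac{c_0^2}4\sum_{\text{successors }S_1\text{ of }S}|S_1|\le\sum_{R\in\mathcal R(S)}d(R).$$
The families $\mathcal R(S)$ are disjoint, and so are the maximal starting cubes inside any $P$. Hence the starting cubes form a Carleson family. By (3.2) and the stopping rule,
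$$\|\Gamma_S\|_{2,R}\le C,\qquad|\langle\Gamma_S\rangle_R^{-1}|\le2/c_0\qquad(R\in\mathcal R(S)).\tag{3.4}$$

*Step 3: neighbours.* Call $R$ *fair* if the open cube $7R$ meets the boundary of no starting cube $S$ with $\ell(S)\ge\ell(R)$. Starting cubes are not fair.

The unfair cubes form a Carleson family. Indeed, let $R\subset P$ be unfair because of $S$. If $\ell(S)\ge\ell(P)$, then $7R$ meets $\partial P$, and such $R$ have total measure $\lesssim|P|$. Otherwise $S\subset9P$, and the cubes made unfair by $S$ have total measure $\lesssim|S|$. Now use Step 2.

If $R\in\mathcal R(S)$ is fair, then the $7^n$ grid cubes making up $7R$ all belong to $\mathcal R(S)$. Put $\Phi^R=\underline A^{-1}\Gamma_S$. By (3.4) and the interior Meyers estimate, the first two bounds in (3.1) hold, with $K_0$ independent of $\varepsilon_0$. A fair child of a fair cube has the same frame.

The fair subcubes of $P$ split into connected trees. The top $S$ of each tree is $P$ or a child of an unfair subcube of $P$, and a single frame $\Phi$ is used throughout the tree. Lemma 2.1, applied to $\Phi1_{5S}$ and $A\Phi1_{5S}$ on each tree, gives
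$$\sum_{\text{fair }R\subset P}\big(\alpha_{\Phi^R}(R)+\alpha_{A\Phi^R}(R)\big)^2|R|\lesssim|P|.$$
Call $R$ good if it is fair and satisfies the last bound in (3.1). By Chebyshev's inequality, the bad cubes form a Carleson family. So do their parents, and (c) follows. ∎

**Lemma 3.2.** One can choose $\kappa=\kappa(n,m,\Lambda)$ so that the following holds. For every $K_0$ there are $\varepsilon_0$ and $C$ such that, if $\Phi$ satisfies (3.1), then
$$\min_{\xi\in V}[\nabla w-\Phi\xi]_{q,R'}\le\tfrac12[\nabla w]_{q,R}+C\big(\alpha_h(R)+[H]_{q,R}\big)$$
for every child $R'$ and every solution $w$ in $5R\times(0,\ell(R))$ with source $H$ and datum $h\in L^2(5R)$.

*Proof.* Normalize $\ell(R)=1$ and $[\nabla w]_{q,R}=1$. If $\alpha_h(R)+[H]_{q,R}>\varepsilon_0$, take $\xi=0$ and $C$ large. In the opposite case we show that the left side is at most $1/2$ when $\varepsilon_0$ is small.

Suppose this fails for $A_k,\Phi_k,w_k,H_k,h_k$, with $\varepsilon_0=1/k$ and a fixed child $R'$. We pass to subsequences freely.

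By Lemma 2.2, $\langle h_k\rangle_R\to c$ with $|c|\le C(n,m,\Lambda)$. Thus $\mathcal Ph_k\to\mathcal Pc$ in $L^q(T_R)$.

The functions $\Phi_k$ and $A_k\Phi_k$ converge weakly in $L^2(5R)$. By the last condition in (3.1), their limits are constant matrices $\bar\Phi$ and $\bar J$ on $3R$. The matrix $\bar\Gamma=(\bar\Phi_\parallel,\bar J_\perp)=\lim\langle\Gamma_k\rangle_R$ is invertible.

Let $\bar A$ be an H-limit of $A_k$ on $T_R$. The columns of $\Phi_k$ are gradients of solutions, so $\bar J=\bar A\bar\Phi$. Therefore $\bar\Phi\xi=0$ implies $\bar\Gamma\xi=0$. It follows that $\bar\Phi$ is invertible and that $\bar A=\bar J\bar\Phi^{-1}$ is constant.

After subtracting constants, $w_k$ converges weakly in $W^{1,2}(T_R)$, and strongly in $L^2(T_R)$, to some $w$. This limit solves the $\bar A$-system with constant datum $c$. Boundary regularity for constant coefficients gives
$$|\nabla^2w|\le C(n,m,\Lambda)\quad\text{on }2R\times(0,1/2).$$

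Let $x_0$ be the centre of $R'$ and put $\xi=\bar\Phi^{-1}\nabla w(x_0,0)$. Then $\pi\bar\Gamma\xi=c$. Choose $z_k$ with $\nabla z_k=\nabla w_k-\Phi_k\xi$. It has source $H_k$ and datum $h_k-\pi\Gamma_k\xi$, and
$$\mathcal P(h_k-\pi\Gamma_k\xi)\to0\quad\text{in }L^q(T_R).$$
Let $z$ be $w$ minus its first order Taylor polynomial at $(x_0,0)$. With $W_k$ as in (2.1), we have $z_k-W_k\to z$ in $L^2(T_R)$. In case (N) this is a choice of constants. In case (R) it holds because $z_k-W_k$ and $z$ have zero trace and $\nabla W_k\to0$.

Since $|z|\lesssim\kappa^{-2}$ on $5R'\times(0,2/\kappa)$, estimate (2.1) gives
$$\limsup_k[\nabla z_k]_{q,R'}\le C(n,m,\Lambda)/\kappa.$$
This constant is independent of $\kappa$ and $K_0$. For large $\kappa$ we have a contradiction. ∎

We now fix $\kappa$, then $K_0$, then $\varepsilon_0$, so that they serve for both problems and both values of $q$. For bad cubes put $\Phi^R=0$. Define
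$$b=\sum_{R\subset Q}\gamma_R^21_R.$$
By (c) and the John–Nirenberg lemma for Carleson sequences,
$$\langle e^{cb}\rangle_Q\le C\tag{3.5}$$
for some $c=c(n,m,\Lambda)>0$.

## 4. The martingale inequality and Theorem 1

Fix $q\in\{q_0,q_1\}$ and write $[\cdot]_R=[\cdot]_{q,R}$. Let $w$ be a solution in $5Q\times(0,\ell(Q))$ with source $H$ and datum $h\in L^2(5Q)$. Assume $\nabla w,H\in L^q(T_Q)$, and let $\mu_R$ be the boundary averages from Lemma 2.2.

Suppose that for each $R\subset Q$ we are given $t$-independent fields $G_R=(\nabla_x\psi_R,0)$ and $\Theta_R$ in $L^q(5R)$, with
$$\operatorname{div}_x(AG_R+\Theta_R)_\parallel=0.$$
These are needed only in Section 5. For Theorem 1 we take $H=G_R=\Theta_R=0$.

Define the *excess*
$$e_R=\min_{\xi\in V}[\nabla w-G_R-\Phi^R\xi]_R.$$
Let $\xi_R$ be a minimizer, with $\xi_R=0$ for bad $R$. Put
$$\begin{aligned}
\sigma_R&=[G_R]_R+[\Theta_R]_R,\\
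\beta_R&=\alpha_h(R)+[H-\Theta_R]_R+\alpha_{G_R}(R)+\alpha_{AG_R+\Theta_R}(R)+\max_{R'}[G_{R'}-G_R]_{R'},\\
X_R&=|\mu_R|^2+e_R^2,\qquad Y_R=\beta_R^2+\gamma_R^2\sigma_R^2.
\end{aligned}$$
A subscript $j$ denotes the value at the cube of generation $j$ containing $x\in Q$. Let $Y=\sum_jY_j$.

**Proposition 4.1.** We have
$$[\nabla w]_R+|\xi_R|\lesssim X_R^{1/2}+\sigma_R+\beta_R,\qquad X_R^{1/2}\lesssim[\nabla w]_R+[H]_R+[G_R]_R.\tag{4.1}$$
There is $C_0=C_0(n,m,\Lambda)$ such that, with $\omega=e^{-C_0b}$ and any $s\in(0,\infty]$,
$$\Big\langle1_{\{Y\le s\}}\,\omega\Big(\sup_jX_j+\sum_je_j^2\Big)\Big\rangle_Q\lesssim X_Q+\langle\min(s,Y)\rangle_Q.\tag{4.2}$$
If $Y\in L^1(Q)$, then $\mu_j$ converges almost everywhere.

*Proof.* Choose $z_R$ with $\nabla z_R=\nabla w-G_R-\Phi^R\xi_R$, and put
$$F_R=\Gamma^R\xi_R+\big((G_R)_\parallel,(AG_R+\Theta_R)_\perp\big).$$
Then $z_R$ is a solution with source $H-\Theta_R$ and datum $h-\pi F_R$. Lemma 2.2 applied to $z_R$ gives
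$$|\mu_P-\langle F_R\rangle_P|\lesssim e_R+\beta_R\qquad(P=R\text{ or }P=R').\tag{4.3}$$
For good $R$, invertibility of $\langle\Gamma^R\rangle_R$ now gives the bound on $\xi_R$ in (4.1). The rest of (4.1) follows from the definition of $e_R$ and Lemma 2.2.

Next, $\alpha_{F_R}(R)\lesssim\gamma_R|\xi_R|+\beta_R$. So (2.2), (4.1) and (4.3) imply
$$|\mu_{R'}-\mu_R|^2\le C_1\big(e_R^2+\gamma_R^2X_R+Y_R\big).\tag{4.4}$$

If $R$ and all its children are good, Lemma 3.2 applied to $z_R$ gives
$$e_{R'}\le\tfrac12e_R+C(\gamma_R|\xi_R|+\beta_R).$$
Otherwise $\gamma_R=1$, and we use $e_{R'}\le[\nabla w-G_{R'}]_{R'}\lesssim[\nabla w]_R+\sigma_R+\beta_R$. In both cases
$$e_{R'}^2\le\tfrac12e_R^2+C\big(\gamma_R^2X_R+Y_R\big).\tag{4.5}$$

Regard $Q$ as a probability space, and let $\mathbb E_j$ be conditional expectation on generation $j$. Since $\mu_j$ is a martingale,
$$\mathbb E_j|\mu_{j+1}|^2=|\mu_j|^2+\mathbb E_j|\mu_{j+1}-\mu_j|^2.$$
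Put $\widetilde X_j=|\mu_j|^2+(2C_1+2)e_j^2$. For $C_0$ large, (4.4) and (4.5) give the key inequality
$$\mathbb E_j\widetilde X_{j+1}+e_j^2+\gamma_j^2X_j\le(1+C_0\gamma_j^2)\widetilde X_j+C_0Y_j.\tag{4.6}$$

Define
$$\omega_j=1_{\{\sum_{i<j}Y_i\le s\}}\exp\Big(-C_0\sum_{i<j}\gamma_i^2\Big).$$
Then $\omega_{j+1}$ is constant on cubes of generation $j$. Also $\omega_{j+1}(1+C_0\gamma_j^2)\le\omega_j$ and $\sum_j\omega_{j+1}Y_j\le\min(s,Y)$. Multiply (4.6) by $\omega_{j+1}$, integrate, and sum in $j$. Using (4.4) once more, we obtain
$$\Big\langle\sum_j\omega_{j+1}\big(e_j^2+|\mu_{j+1}-\mu_j|^2\big)\Big\rangle_Q\lesssim X_Q+\langle\min(s,Y)\rangle_Q.\tag{4.7}$$

Consider the martingale $\nu_j=\mu_0+\sum_{i<j}\omega_{i+1}^{1/2}(\mu_{i+1}-\mu_i)$. By Doob's inequality, $\langle\sup_j|\nu_j|^2\rangle_Q$ is also bounded by the right side of (4.7).

On $\{Y\le s\}$ the numbers $a_j=\omega_j^{-1/2}$ increase to $\omega^{-1/2}$. Summation by parts gives
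$$\mu_j=a_j\nu_j-\sum_{i<j}(a_{i+1}-a_i)\nu_i.$$
Hence $\omega^{1/2}|\mu_j|\le2\sup_i|\nu_i|$ on this set. Together with (4.7), this proves (4.2).

If $Y\in L^1$, take $s=\infty$. Then $\nu_j$ converges almost everywhere, and $\omega>0$ almost everywhere by (3.5). The last formula shows that $\mu_j$ converges. ∎

**Proof of Theorem 1.** Use a grid containing $Q$. Apply Proposition 4.1 with $w=u$, $q=q_1$ and $H=G_R=\Theta_R=0$. Then $Y=\sum_R\alpha_h(R)^21_R$, so Lemma 2.1 gives $\langle Y\rangle_Q\lesssim\|h\|_{2,5Q}^2$.

Since $q_1<2(n+1)/n$, Young's convolution inequality gives
$$\|\mathcal Ph\|_{q_1,\,5Q\times(0,2\ell(Q))}\lesssim\|h\|_{2,9Q}.$$
By (2.1), $\nabla u\in L^{q_1}(T_Q)$, as the proposition requires, and $X_Q^{1/2}\lesssim\|\nabla u\|_{2,D}+\|h\|_{2,9Q}$.

If $x\in R$, then $B^+(x,\ell(R))\subset T_R$. So (4.1) gives $\mathcal C_Q(\nabla u)^2\lesssim\sup_jX_j+Y$. The weighted estimate now follows from (4.2) with $s=\infty$. By (3.5), $\langle\omega^{-\delta}\rangle_Q\le C$ for small $\delta$. Hölder's inequality then gives the $L^\delta$ estimate.

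For almost every $x$ we have $b(x)<\infty$, $e_j\to0$, $\beta_j\to0$, and $\mu_j$ converges. Only finitely many bad cubes contain such an $x$, so its cubes $R_j$ eventually carry one frame $\Phi$. There are countably many frames. We may therefore assume that $x$ is an $L^{q_1}$ Lebesgue point of $\Phi$ and $\Gamma$, and a Lebesgue point of $h$.

By (3.1) and (4.3), $\xi_j$ converges to some $\xi$ with $\Gamma(x)\xi=\lim\mu_j$. Hence $[\nabla u-\Phi(x)\xi]_{q_1,R_j}\to0$. Put $\nabla u(x,0)=\Phi(x)\xi$. By Lemma 2.2,
$$\pi\underline A(x)\nabla u(x,0)=\lim_j\langle h\rangle_{R_j}=h(x).\qquad∎$$

## 5. Comparison of two operators

For $x\in Q$ put $\mathcal M_QF(x)=\sup_{x\in R\subset Q}[F]_{2,R}$. A sequence of functions $U_k$ on $Q$ is *tight* if $\sup_k|\{|U_k|>\lambda\}|\to0$ as $\lambda\to\infty$.

**Lemma 5.1.** Let $Q$ be a unit grid cube. Let $A_k,A_k^\circ\in\mathcal A(\Lambda)$ satisfy $A_k-A_k^\circ\to0$ in $L^1(5Q)$. In $5Q\times(0,1)$, let $u_k$ be a solution for $A_k$ with zero source and datum $h_k\in L^2(5Q)$, and let $v_k$ be a null solution for $A_k^\circ$. Assume that
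$$\sup_k[\nabla v_k]_{q_1,Q}<\infty,\qquad[\nabla(u_k-v_k)]_{q_0,Q}\to0.$$
Let $Z_k\subset Q$ be measurable sets with $\sup_{Z_k}\sum_{R\subset Q}\alpha_{h_k}(R)^21_R\to0$. Then $1_{Z_k}\mathcal M_Q\nabla(u_k-v_k)\to0$ in measure.

*Proof.* We drop the index $k$ and put $E=A-A^\circ$.

Apply Proposition 4.1 to $v$ and $A^\circ$, with exponent $q_1$ and zero auxiliary fields. Mark the resulting objects with $\circ$. By (3.5), (4.1) and (4.2), the functions
$$U=1+b+b^\circ+\sup_j\big([\nabla v]_{q_1,R_j}+|\xi_j^\circ|\big)+\Big(\sum_j(e_j^\circ)^2\Big)^{1/2}$$
form a tight sequence.

The difference $w=u-v$ is a solution for $A$ with source $H=E\nabla v$ and datum $h$. We shall apply Proposition 4.1 to it with exponent $q_0$.

*The auxiliary fields.* Define $r$ by $1/r=1/q_0-1/q_1$. Put $\eta_R=\|E\|_{r,5R}$ and $\eta^*=\sup_j\eta_j$. The functions $\eta^*$ are uniformly bounded, and they tend to zero in measure by the maximal theorem.

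Split the $A^\circ$-good cubes into maximal connected trees. Consider a tree with top $S$ and frame $\Phi^\circ$. Solve, column by column,
$$\operatorname{div}_x(A\Psi+E\Phi^\circ)_\parallel=0\ \text{ in }5S,\qquad\Psi=(\nabla_x\psi,0),\quad\psi\in W_0^{1,2}(5S).$$
By the Meyers and Hölder inequalities,
$$\|\Psi\|_{q_0,5S}+\|E\Phi^\circ\|_{q_0,5S}\lesssim\eta_S.\tag{5.1}$$
For $R$ in this tree put $G_R=\Psi\xi_R^\circ$ and $\Theta_R=E\Phi^\circ\xi_R^\circ$. For $A^\circ$-bad cubes put $G_R=\Theta_R=0$.

Define
$$\rho(x)^2=\eta^*(x)^2+\sum_{\text{trees}}\Big(\sup_R[\Psi]_{q_0,R}^2+\sum_R\big(\alpha_\Psi(R)^2+\alpha_{A\Psi+E\Phi^\circ}(R)^2\big)\Big),$$
where $R$ runs over the cubes of the tree that contain $x$.

The contribution of one tree has integral $\lesssim\eta_S^2|S|$. For the supremum, this follows from (5.1) and Kolmogorov's inequality, since $2<q_0$. For the sum, it follows from (5.1) and Lemma 2.1.

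Each top is a child of a bad cube, so at most $b^\circ(x)$ tops contain $x$. Therefore, by (3.5),
$$\int_Q\rho^2\lesssim\int_Q(\eta^*)^2(1+b^\circ)\longrightarrow0.$$

*The error terms.* Let $x\in R$. By Hölder's inequality,
$$\sigma_R\lesssim\rho(x)U(x),\qquad[H-\Theta_R]_{q_0,R}\lesssim\eta_Re_R^\circ.$$

If $R$ and $R'$ are both $A^\circ$-good, then (3.1) and the minimality of $e_{R'}^\circ$ give
$$|\xi_{R'}^\circ-\xi_R^\circ|\lesssim[\Phi^\circ(\xi_{R'}^\circ-\xi_R^\circ)]_{q_1,R'}\lesssim e_R^\circ.$$
Hence $[G_{R'}-G_R]_{q_0,R'}\lesssim\rho(x)e_R^\circ$ in this case.

Otherwise $\gamma_R^\circ=1$, and $R'$ is either bad or the top of a tree. By (5.1) and (4.1), $[G_{R'}]_{q_0,R'}\lesssim\eta_R[\nabla v]_{q_1,R}$. So in all cases
$$\max_{R'}[G_{R'}-G_R]_{q_0,R'}\lesssim\rho(x)\big(e_R^\circ+\gamma_R^\circ U(x)\big).$$

The terms $\alpha_{G_R}(R)$ and $\alpha_{AG_R+\Theta_R}(R)$ have square sum over $R\ni x$ at most $C\rho^2U^2$. Altogether,
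$$Y\lesssim\sum_{R\subset Q}\alpha_h(R)^21_R+\rho^2U^4.$$
Thus $1_ZY\to0$ in measure.

*Conclusion.* Since $Q$ is bad, $G_Q=0$, and (4.1) gives $X_Q\to0$. Choose $s_k\to0$ with $|Z\cap\{Y>s_k\}|\to0$. The weights $1/\omega$ are tight, so (4.2) with $s=s_k$ gives $1_Z\sup_jX_j\to0$ in measure. Finally, by (4.1),
$$\mathcal M_Q(\nabla w)^2\lesssim\sup_jX_j+\rho^2U^2+Y.\qquad∎$$

## 6. Proofs of Theorem 2 and Corollary 3

We normalize finite energy functions to lie in $L^{2(n+1)/(n-1)}$. For $f\in\dot H^{1/2}$ and $g\in\dot H^{-1/2}$, let $\mathcal U[f,g]$ be the finite energy solution in $\{t\ne0\}$ whose trace jumps by $f$ and whose conormal derivative jumps by $g$. It is a combination of a double and a single layer potential. An energy solution $u$, extended by zero, equals $\mathcal U[f_u,g_u]$.

We quote the following $L^2$ bounds, valid for all matrices in $\mathcal A(\Lambda)$. See [R, AS] and [AM2, Theorems 1.1 and 1.3, Corollary 1.4].
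$$\|\widetilde N(\nabla\mathcal U[f,g])\|_2\lesssim\|\nabla f\|_2+\|g\|_2,\tag{6.1}$$
$$\sup_{t>0}\|\mathcal U[f,g](\cdot,t)\|_2\lesssim\|f\|_2+\|g\|_{\dot H^{-1}},\tag{6.2}$$
$$\|\nabla f_u\|_2+\|g_u\|_2\lesssim\|\widetilde N(\nabla u)\|_2.\tag{6.3}$$

We also use $\|F\|_{L^2(\mathbb R^{n+1}_+)}\lesssim\|\widetilde NF\|_{p_0}$ with $p_0=2n/(n+1)$ [HMM, Appendix]. Applied to $F1_{T_R}$, it shows that $(\mathcal M_QF)^{p_0}$ is dominated by the Hardy–Littlewood maximal function of $(\widetilde NF)^{p_0}$. Hence
$$\|\mathcal M_QF\|_{L^2(Q)}\lesssim\|\widetilde NF\|_2.\tag{6.4}$$

Put $\Omega_Q=40Q\times(0,20\ell(Q))$. Since $\kappa\ge100$, this box lies in $2\hat Q\times(0,\ell(\hat Q)/2)$. Constants may now depend on $K$.

**Lemma 6.1.** There is $p=p(n,m,\Lambda,K)>2$ with the following property. If the problem is $K$-solvable for $A^\circ\in\mathcal A(\Lambda)$, then null solutions for $A^\circ$ in $\Omega_Q$ satisfy
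$$\|\mathcal M_Q(\nabla v)\|_{p,Q}\le C\|\nabla v\|_{2,\Omega_Q}.$$

*Proof.* By scaling, let $Q$ be the unit cube centred at $0$, and let $\|\nabla v\|_{2,\Omega_Q}=1$. Subtract a constant so that $\|v\|_{W^{1,2}(\Omega_Q)}\lesssim1$, with $f_v=0$ in case (R).

*Step 1: both $\nabla f_v$ and $g_v$ are bounded in $L^2((-8,8)^n)$.* Let $\psi\in C_c^\infty((-8,8)^n)$ with $\|\psi\|_2=1$. Let $y$ be the energy solution for $(A^\circ)^*$ with $g_y=\operatorname{div}\psi$ in case (N), or with $f_y=\psi$ in case (R).

Every energy solution $u$ for $A^\circ$ satisfies Green's identity $(g_u,f_y)=(f_u,g_y)$. By solvability and (6.3), this gives $|(g_u,f_y)|\lesssim\|g_u\|_2$ in case (N), and $|(f_u,g_y)|\lesssim\|\nabla f_u\|_2$ in case (R). We may prescribe $g_u$, respectively $f_u$, freely in $C_c^\infty$. So in both cases
$$\|f_y\|_2+\|g_y\|_{\dot H^{-1}}\lesssim1.$$
By (6.2), $\sup_t\|y(\cdot,t)\|_2\lesssim1$.

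Take a real $\chi\in C_c^\infty((-14,14)^{n+1})$ equal to one on $(-12,12)^{n+1}$. The boundary condition for $y$ is homogeneous away from $\operatorname{supp}\psi$. So Caccioppoli's inequality bounds $y$ in $W^{1,2}$ on $\operatorname{supp}\nabla\chi\cap\{t>0\}$.

Consider
$$\iint A^\circ\nabla(\chi v)\cdot\overline{\nabla y}-\iint A^\circ\nabla v\cdot\overline{\nabla(\chi y)}.$$
Only terms containing $\nabla\chi$ survive, so this difference is $O(1)$. Its modulus is $|(\nabla f_v,\psi)|$ in case (N), and $|(g_v,\psi)|$ in case (R). The other component of the boundary data is zero, so Step 1 is proved.

*Step 2: the estimate with $p=2$.* Take $\chi_0\in C_c^\infty((-8,8)^n)$ equal to one on $(-6,6)^n$, and put $\mathcal U=\mathcal U[\chi_0f_v,\chi_0g_v]$. By Step 1, $\mathcal U$ has bounded energy. By (6.1) and (6.4), $\|\mathcal M_Q(\nabla\mathcal U)\|_{2,Q}\lesssim1$.

The function $z=v1_{\{t>0\}}-\mathcal U$ has no jumps over $(-6,6)^n$. So it is a weak solution in $(-6,6)^{n+1}$, with bounded energy. By $t$-independence, $\partial_tz$ is also a local solution.

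The Caccioppoli and Meyers estimates bound $\nabla z$ and $\partial_t\nabla z$ in $L^{q_1}((-2,2)^{n+1})$. Hence $\sup_{|t|<1}|\nabla z(\cdot,t)|$ is bounded in $L^{q_1}(3Q)$. Since $q_1>2$, the maximal theorem gives $\|\mathcal M_Q(\nabla z)\|_{2,Q}\lesssim1$. This proves the estimate with $p=2$.

*Step 3: self-improvement.* Write $F=\mathcal M_Q(\nabla v)$ and $\lambda_0=1+[\nabla v]_{2,Q}$. For $\lambda\ge\lambda_0$, consider the maximal cubes $R\subset Q$ with $[\nabla v]_{2,R}>\lambda$. On such a cube $F=\mathcal M_R(\nabla v)$, and $\|\nabla v\|_{2,\Omega_R}\lesssim[\nabla v]_{2,\hat R}\le\lambda$. Step 2 applied to these cubes gives
$$\int_{\{F>\lambda\}}F^2\le C\lambda^2|\{F>\lambda\}|.$$
Multiply by $(p-2)\lambda^{p-3}$ and integrate over $(\lambda_0,N)$. With $F_N=\min(F,N)$, we get
$$\int_QF^2F_N^{p-2}\le\lambda_0^{p-2}\int_QF^2+C(p-2)\int_QF_N^p.$$
For $p-2$ small, absorb the last term and let $N\to\infty$. ∎

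**Proof of Theorem 2.** Use the $\kappa$-adic grid on $\mathbb R^n$. Put
$$Sh=\Big(\sum_R\alpha_h(R)^21_R\Big)^{1/2},\qquad\mathcal Gh=Sh+\sup_R|\langle h\rangle_R|1_R.$$
Then $\|\mathcal Gh\|_s\le C_s\|h\|_s$ for $2\le s<\infty$. For $s=2$, use Lemma 2.1 and the maximal theorem. The same lemma shows that the mean oscillation of $(Sh)^2$ on a grid cube $R$ is $\lesssim\langle|h|^2\rangle_{5R}$. The case $s>2$ therefore follows from the Fefferman–Stein sharp function inequality.

Let $u$ be an energy solution with datum $h\in L^s$, and let $p$ be as in Lemma 6.1.

*Claim.* There is $C_2$ such that, for each $M\ge2$, the following holds once $\varepsilon$ is small enough in terms of $M,n,m,\Lambda,K$. If $[\nabla u]_{2,\hat Q}\le\lambda$, then
$$|\{x\in Q:\mathcal M_Q(\nabla u)>M\lambda,\ \mathcal Gh\le\varepsilon\lambda\}|\le C_2M^{-p}|Q|.\tag{6.5}$$

Suppose that (6.5) fails along a sequence $\varepsilon=\varepsilon_k\to0$. Normalize $Q$ to be a unit cube and $\lambda=1$, and drop the index $k$. Let $A^\circ=A_{3\hat Q}$ and $Z=Q\cap\{\mathcal Gh\le\varepsilon\}$.

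Since $Z$ is nonempty, $[\mathcal Ph]_{q_1,\hat Q}\lesssim\varepsilon$. By (2.1), $\nabla u$ is bounded in $L^{q_1}(\Omega_Q)$.

Define a null solution $v$ for $A^\circ$ in $\Omega_Q$ by the Lax–Milgram lemma. In case (N), require $v=u$ on the top and sides. In case (R), require $v=u-\varphi_t*f_u$ on the whole boundary. The energy estimate and Hölder's inequality give
$$\|\nabla(u-v)\|_{2,\Omega_Q}\lesssim\|(A-A^\circ)\nabla u\|_{2,\Omega_Q}+\|\mathcal Ph\|_{2,\Omega_Q}\longrightarrow0.$$
By (2.1), $[\nabla v]_{q_1,Q}$ is bounded. By interpolation, $[\nabla(u-v)]_{q_0,Q}\to0$.

Lemmas 5.1 and 6.1 now bound the left side of (6.5) by
$$|\{\mathcal M_Q(\nabla v)>M/2\}|+o(1)\le C_3M^{-p}+o(1),$$
where $C_3=C_3(n,m,\Lambda,K)$. With $C_2=2C_3$ this is a contradiction, and the claim follows.

Put $s_0=(2+p)/2$. Choose $M$ with $C_2M^{s_0-p}\le1/2$, and then $\varepsilon$ as in the claim. Let
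$$F_\tau(x)=\sup\{[\nabla u]_{2,R}:x\in R,\ \ell(R)\ge\tau\}.$$
This function is bounded, and
$$\int F_\tau^2\le\sum_{\ell(R)\ge\tau}[\nabla u]_{2,R}^2|R|\lesssim\tau^{-1}\|\nabla u\|_2^2<\infty.$$
So $F_\tau\in L^s$. Apply (6.5) to the maximal cubes with $\ell(Q)\ge\tau$ and $[\nabla u]_{2,Q}>\lambda$. This gives
$$|\{F_\tau>M\lambda\}|\le C_2M^{-p}|\{F_\tau>\lambda\}|+|\{\mathcal Gh>\varepsilon\lambda\}|.$$
For $2\le s\le s_0$, integrate against $\lambda^{s-1}d\lambda$ and absorb. We obtain $\|F_\tau\|_s\le C_s\|h\|_s$, uniformly in $\tau$. Since $\widetilde N(\nabla u)\lesssim\sup_\tau F_\tau$, the theorem follows. ∎

**Proof of Corollary 3.** For Hermitian, constant and block diagonal matrices, (N) and (R) are $K$-solvable with $K=K(n,m,\Lambda)$ [AAM, AMM]. Adding a constant real antisymmetric matrix to a scalar equation does not change its solutions, so it preserves solvability of (R). All our hypotheses are invariant under taking adjoints. Thus Theorem 2 applies to $A$ and $A^*$.

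We use two further results.

* By [AM2, Theorems 1.8 and 1.9], solvability for energy solutions at an exponent in a certain open interval $I_L\ni2$ implies compatible well-posedness. For (R), it also implies compatible well-posedness of the Dirichlet problem for $L^*$ in the dual Lebesgue, BMO or Hölder space. Under De Giorgi estimates, $I_L\supset(1-\epsilon',2+\epsilon')$.
* Let $A^\sharp$ equal $A$ for $t>0$, and $A$ with the signs of its mixed blocks reversed for $t<0$. Suppose $A$, $A^\sharp$ and their adjoints satisfy De Giorgi estimates. Then by [AM1, §10], solvability of (N) or (R) at exponent $2$ extends to $1-\epsilon'<p\le2$.

The first result proves part 1. For parts 2 and 3, it remains to check the De Giorgi estimates.

Solutions for $A_Q$ and $A_Q^\sharp$ satisfy
$$\int_{B_{\vartheta r}}|\nabla v|^2\le C\vartheta^{n-1+2a}\int_{B_r}|\nabla v|^2\qquad(0<\vartheta<1),$$
with uniform $C$ and $a>0$. For real matrices this is De Giorgi's theorem. For constant $A_Q$, both matrices depend on $t$ alone, and solutions are Lipschitz by tangential differentiation.

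Let $u$ be a solution for $A$ or $A^\sharp$ in $B_{2r}$. Take $Q$ of side $2r$ containing the projection of $B_r$. Compare $u$ in $B_r$ with the solution for $A_Q$ or $A_Q^\sharp$ that has the same boundary values. By (1.3) and Meyers' estimate,
$$\int_{B_{\vartheta r}}|\nabla u|^2\le C\big(\vartheta^{n-1+2a}+\varepsilon^{1-2/q_1}\big)\int_{B_{2r}}|\nabla u|^2.$$
Choose $\vartheta$ small, then $\varepsilon$ small, and iterate. This gives the De Giorgi estimate with exponent $a/2$. The adjoints are treated in the same way. ∎

## 7. Proof of Theorem 4

As in [Mo], take
$$A=\begin{pmatrix}I&c(x)\\-c(x)^T&1\end{pmatrix},$$
with $c$ real, bounded and divergence free. Then $L=-\Delta$. The harmonic extension of $f$ has conormal derivative
$$g=-|D|f-c\cdot\nabla f,\qquad|D|=(-\Delta_x)^{1/2}.$$

Choose $M>4$ with $(M/4)^p>4$. Let $\psi\ge0$ be a nonzero smooth $1$-periodic function on $\mathbb R$ that vanishes on $[0,1/2]$. The singular integral formula for $|D|$ shows that $|D|\psi<0$ on $[0,1/2]$. After multiplying $\psi$ by a constant, we have $|D|\psi\le-M$ there. Let $\phi$ be periodic with $\phi'=|D|\psi$. Then $|D|\phi=-\psi'$.

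We construct real $f_j,c_j\in C_c^\infty(\mathbb R^n)$ and decreasing open sets $O_j$ such that
$$\operatorname{div}c_j=0,\qquad|c_j|\le\|\psi'\|_\infty+1,\qquad|O_j|\ge4^{-j},$$
$$c_j=0\quad\text{and}\quad|\nabla f_j|>(M/4)^j\quad\text{on }O_j.$$
Start with the unit cube $O_0$, with $c_0=0$, and with any suitable $f_0$.

Given stage $j$, choose finitely many disjoint small balls in $O_j$, each with a smooth cutoff $0\le\chi\le1$ supported in it. Arrange that the interiors of the sets $\{\chi=1\}$ cover at least three quarters of $O_j$. Arrange also that each ball has a unit vector $e$ with $\partial_ef_j>|\nabla f_j|/2$ throughout the ball.

For each ball choose a unit vector $k\perp e$; this uses $n\ge2$. Summing over the balls, put
$$\begin{aligned}
f_{j+1}&=f_j+\sum N^{-1}\chi\,(\partial_ef_j)\,\phi(Nk\cdot x),\\
c_{j+1}&=c_j+\sum(e\,\partial_k-k\,\partial_e)\big(N^{-1}\chi\,\psi(Nk\cdot x)\big).
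\end{aligned}$$
Then $c_{j+1}$ is divergence free. On each ball it equals $\chi\psi'(Nk\cdot x)e+O(1/N)$, so it has the required bound for large $N$.

Let $O_{j+1}$ consist of the interior points of the sets $\{\chi=1\}$ at which $Nk\cdot x\in(0,1/2)+\mathbb Z$. For large $N$ we have $|O_{j+1}|\ge|O_j|/4$. On this set $c_{j+1}=0$ and
$$|\nabla f_{j+1}|\ge(M/2-1)|\nabla f_j|-O(1/N)>(M/4)^{j+1}.$$

Next we estimate the change in $g_j=-|D|f_j-c_j\cdot\nabla f_j$. Expand $\phi$ in a Fourier series and use $\big||\zeta+\eta|-|\eta|\big|\le|\zeta|$. For $a\in C_c^\infty$ this gives
$$|D|\big(N^{-1}a\,\phi(Nk\cdot x)\big)=a\,(|D|\phi)(Nk\cdot x)+O(1/N)\quad\text{in }L^2\cap L^\infty.$$
Since $e\perp k$ and $c_j=0$ on the balls,
$$c_{j+1}\cdot\nabla f_{j+1}-c_j\cdot\nabla f_j=\sum\chi(\partial_ef_j)\psi'(Nk\cdot x)+O(1/N)$$
in the same space. The main terms cancel, so $\|g_{j+1}-g_j\|_{L^2\cap L^\infty}=O(1/N)$.

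Let $u_j$ be the harmonic extension of $f_j$. Then
$$\|\nabla(u_{j+1}-u_j)\|_2\approx\|f_{j+1}-f_j\|_{\dot H^{1/2}}=O(N^{-1/2}).$$
After stage $j$, choose $0<t_j<2^{-j}$ with $|\nabla u_j(x,t_j)|>\frac12(M/4)^j$ on $O_j$.

Take the successive values of $N$ so large that $g_j\to g$ in $L^2\cap L^\infty$ and $u_j\to u$ in energy. By interior estimates for harmonic functions, we can also ensure that
$$|\nabla u(x,t_j)|\ge\tfrac14(M/4)^j\qquad(x\in O_j,\ j\ge0).$$

Once $c_j(x)\ne0$, this value is never changed. So $c_j$ converges pointwise and boundedly to a divergence free field $c$. The weak formulation passes to the limit, and $u$ is an energy solution for $A$ with $g_u=g$. By the mean value property,
$$\int_{O_0}\widetilde N(\nabla u)^p\gtrsim4^{-j}(M/4)^{jp}\longrightarrow\infty.$$
Since $t_j\to0$, the same holds for every truncation of $\widetilde N$. ∎
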